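\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}

\def\bP{{\mathbb P}}
\def\bG{{\mathbb G}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\cK{{\mathcal K}}
\def\fS{{\mathfrak S}}
\def\Pic{\mathrm{Pic}}
\def\Aut{\mathrm{Aut}}
\def\Bir{\mathrm{Bir}}
\def\Br{\mathrm{Br}}
\def\Gal{\mathrm{Gal}}
\def\Cr{\mathrm{Cr}}
\def\GL{\mathsf{GL}}

\begin{document}
\title[Conjugacy in the space Cremona group]{Conjugacy classes of large finite groups\\ in the space Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every sufficiently large finite subgroup of the space Cremona group of order prime to $30$ is linearizable, and classify such actions up to conjugation. We also determine the number of conjugacy classes of elements of order $n$, for all but finitely many $n$.
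\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

A basic problem about the Cremona group
$$
\Cr_d=\Bir(\bP^d)
$$
over $k=\mathbb C$ is to describe its finite subgroups up to conjugation. In the plane, much is known. The groups are listed in \cite{DI}, the linearizable actions are determined in \cite{PSY}, and conjugacy is settled for linear actions in \cite{CTZ} and for actions on del Pezzo surfaces in \cite{CTZ2}. By \cite{Blanc}, the elements of order $n$ in $\Cr_2$ form
\begin{itemize}
\item infinitely many conjugacy classes, if $n$ is even, $n=3$, or $n=5$,
\item three, respectively nine, classes, if $n=9$, respectively $n=15$,
\item a single class, otherwise.
\end{itemize}

In dimension three, the general theorems concern finite subgroups as {\em abstract} groups: the Jordan property \cite{PS}, the structure of $p$-groups \cite{PSp,Xu}, and the lists of simple groups \cite{Pro-simple} and of abelian groups \cite{Loginov}. Conjugacy has been studied for particular groups and threefolds, using birational rigidity or Burnside invariants \cite{KT}. We know of no $n>1$ for which all elements of order $n$ in $\Cr_3$ were known to be conjugate.

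In this paper, we solve the conjugacy problem in $\Cr_3$ for all but finitely many groups of order prime to $30$. Our main result, proved in Section~\ref{sect:lin}, is:

\begin{theo}
\label{thm:main}
There is a constant $N$ such that every finite subgroup $G\subset \Cr_3$ with
$$
\gcd(|G|,30)=1,\quad |G|>N,
$$
is conjugate to a group of diagonal matrices acting on $\mathbb A^3$.
\end{theo}

Diagonal actions were classified in \cite{RY}, and we obtain:

\begin{coro}
\label{coro:class}
A group $G$ of order $>N$ and prime to $30$ embeds into $\Cr_3$ if and only if
$$
G\simeq C_a\times C_b\times C_c,\quad a\mid b\mid c.
$$
In this case, all subgroups of $\Cr_3$ isomorphic to $G$ are conjugate. The number of actions $G\hookrightarrow \Cr_3$, up to conjugation, is $1$ if $a=1$, and $\varphi(a)/2$ otherwise, where $\varphi$ is the Euler function.
\end{coro}

None of the primes $2,3,5$ can be allowed in Theorem~\ref{thm:main}. This is part of our second result, a three-dimensional counterpart of \cite{Blanc}, proved in Section~\ref{sect:conj}:

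\begin{theo}
\label{thm:elements}
For $n>N$, the elements of order $n$ in $\Cr_3$ form a single conjugacy class if $\gcd(n,30)=1$, and uncountably many classes otherwise.
\end{theo}

By analogy with reductive groups, Popov \cite{Popov} calls $p$ a {\em torsion prime} of $\Cr_d$ if some finite abelian $p$-subgroup of $\Cr_d$ lies in no algebraic torus, and raises the problem of finding these primes. For $d=2$ they are $2,3,5$. As a byproduct, we decide whether their number is finite in all dimensions but four:

\begin{theo}
\label{thm:torsion}
The group $\Cr_3$ has finitely many torsion primes. For $d\ge 5$, every prime is a torsion prime of $\Cr_d$.
\end{theo}

The proof of Theorem~\ref{thm:main} starts with the equivariant Minimal Model Program. Fano threefolds are handled by boundedness, as in \cite{PS,Xu}. The difficulty lies in fibrations on whose base $G$ acts nontrivially. These are unbounded, and most of them carry no torus action, so we have to use that the threefold is rational, although the map to $\bP^3$ is not equivariant. In Section~\ref{sect:fib}, we show that a fibration of a rational threefold into irrational surfaces of degree $1,\ldots,4$ has boundedly many bad fibers. When a large group acts on the base, it follows that there are at most two, and this produces a torus action.

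That section is in the tradition of the irrationality theorems of Sarkisov \cite{Sarkisov}, Alexeev \cite{Alexeev} and Pukhlikov \cite{Pukhlikov}, but it needs no assumption on singularities. The use of boundedness for Sarkisov links over a point comes from \cite{BLZ,BCDP}, and the minimal model program for a surface with a Brauer class from \cite{CI}. We do not compute $N$, and the groups of order at most $N$ are left open.

\section{Basic notions}
\label{sect:gen}

\subsection*{Diagonal actions}
Let $G$ be a finite group. A {\em $G$-field} is a finitely generated extension of $k$ with an action of $G$ by $k$-automorphisms, not necessarily faithful. It is {\em diagonal} if it equals $k(x_1,\ldots,x_d)$, for algebraically independent $G$-eigenvectors $x_i$. Theorem~\ref{thm:main} asserts that $k(\bP^3)$ is a diagonal $G$-field. We freely use equivariant resolution, the equivariant Minimal Model Program (MMP) \cite{Pro-MMP}, and the rationality of unirational curves and surfaces.

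\subsection*{Surfaces over $k(t)$}
Let $F\simeq k(t)$. A {\em surface over $F$} is a smooth projective geometrically rational surface $\Sigma$, and $\bar\Sigma$ is its base change to $\bar F$. We have $\Br(F)=0$, and $\Sigma(F)\neq\emptyset$ by \cite{GHS}. A {\em Mori model} is either a del Pezzo surface of Picard rank $1$, or a conic bundle $\Sigma\to\bP^1_F$ of Picard rank $2$. We recall from \cite{Isk79,Isk96}:
\begin{itemize}
\item Every minimal surface is a Mori model. Those with $K_\Sigma^2\ge 5$ are $\bP^2_F$, $\bP^1$-bundles over $\bP^1_F$, and del Pezzo surfaces of Picard rank $1$ and degree $5$, $6$, or $8$.
\item Every surface with $K_\Sigma^2\ge 5$ is rational over $F$.
\item Birational maps between Mori models factor into links. By \cite[Theorem 2.6]{Isk96}, the links starting from a model with $K_\Sigma^2\le 4$ are:
\begin{itemize}
\item[\bf (a)] elementary transformations of conic bundles;
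\item[\bf (b)] Geiser and Bertini links between isomorphic del Pezzo surfaces;
\item[\bf (c)] the exchange of the two conic bundle structures on a del Pezzo surface of Picard rank $2$ and degree $1$, $2$, or $4$;
\item[\bf (d)] the blowup of an $F$-point on a quartic del Pezzo surface, giving a cubic surface with a conic bundle, and its inverse.
\end{itemize}
\end{itemize}
We say that a Mori model has {\em low degree} if $1\le K_\Sigma^2\le 4$. By this list, any Mori model birational to one of low degree has low degree.

For a del Pezzo surface, let $W$ be the group of isometries of $\Pic(\bar\Sigma)$ fixing $K_\Sigma$. Its order divides $2^{14}\cdot 3^5\cdot 5^2\cdot 7$, and is prime to $7$ if $K_\Sigma^2\ge 3$. If $K_\Sigma^2\le 5$, then $\Aut(\bar\Sigma)$ embeds into $W$.

\subsection*{Conics over rational surfaces}
Let $L\simeq k(\bP^2)$, let $\cK$ be the function field of a conic over $L$, and let $\alpha\in\Br(L)$ be the class of this conic. On a normal projective model $B$ of $L$, we write $\Delta=\Delta_B$ for the reduced curve along which $\alpha$ ramifies. The residues of $\alpha$ are nontrivial double covers of the normalized components of $\Delta$. If $B$ is smooth, they branch only over singular points of $\Delta$, see \cite[Section 3]{AM}.

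A {\em pencil} is a subfield $F\simeq k(t)$ with $L=F(\bP^1)$. We denote by $r(F)$ the number of geometric points of $\bP^1_F$ at which $\alpha$ ramifies. A relatively minimal conic bundle over $\bP^1_F$ with function field $\cK$ is a Mori model of $\cK/F$, of degree $8-r(F)$. Its degenerate fibers lie over the ramification points, and their components are defined over the quadratic extensions given by the residues.

The following observation underlies the MMP of \cite{CI}.

\begin{lemm}
\label{lemm:CI}
Let $B$ be smooth and $0\le c<1$. If $E\subset B$ is an irreducible curve with $(K_B+c\Delta)\cdot E<0$, then $K_B\cdot E<0$.
\end{lemm}

\begin{proof}
This is clear if $E\not\subset\Delta$. If $E\subset \Delta$, then
$$
(K_B+\Delta)\cdot E=2p_a(E)-2+(\Delta-E)\cdot E\ge 0,
$$
because a nontrivial double cover of $\bP^1$ has at least two branch points. Now write $K_B+c\Delta=(1-c)K_B+c(K_B+\Delta)$.
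\end{proof}

\subsection*{Sarkisov links}
Fano threefolds with canonical singularities are bounded \cite[Theorem 1.2]{KMMT}. Thus we can fix $m,h,e$ such that $|-mK_V|$ embeds every such threefold $V$ into $\bP^h$, with degree at most $e$.

We use the Sarkisov program \cite{Corti,HM} in the form of \cite[Section 3 and Theorem 4.28]{BLZ}, with no group action. Let $X_0\to B_0$ be a Mori fiber space with $X_0$ a rational threefold. Then there is a chain of Mori fiber spaces
\begin{equation}
\label{eqn:chain}
X_0/B_0\dashrightarrow X_1/B_1\dashrightarrow\cdots\dashrightarrow X_l/B_l=\bP^3/\mathrm{pt},
\end{equation}
and, for each $i<l$, there are morphisms with connected fibers
$$
B_i\to R_i\leftarrow B_{i+1}
$$
and a $\bQ$-factorial terminal threefold $Y_i\to R_i$ such that
\begin{itemize}
\item $\rho(Y_i/R_i)=2$, and $Y_i$ maps to $X_i$ and to $X_{i+1}$ by birational contractions over $R_i$,
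\item the general fiber of $Y_i\to R_i$ is isomorphic in codimension one to a terminal weak Fano variety.
\end{itemize}
We view all $k(B_i)$ and $k(R_i)$ as subfields of $k(X_0)$.

\begin{lemm}
\label{lemm:links}
The following hold, where $r$ and $\Delta$ refer to the generic fiber of $X_i\to B_i$.
\begin{enumerate}
\item If $\dim B_i=2$ and $\dim R_i=1$, then $k(R_i)$ is a pencil in $k(B_i)$ with $r(k(R_i))\le 7$.
\item If $\dim B_i=2$ and $\dim R_i=0$, then $B_i$ is a Du Val del Pezzo surface, and $-(4K_{B_i}+\Delta)$ is ample.
\item If $\dim B_i=1$ and $\dim R_i=0$, then $X_i$ is birational, over $B_i\simeq \bP^1$, to a subvariety of $\bP^h\times\bP^1$ of degree at most $e+27m^2$.
\end{enumerate}
\end{lemm}

\begin{proof}
In (1), a general fiber $S$ of $X_i\to R_i$ is a smooth surface dominated by a weak del Pezzo surface, so that $K_S^2\ge 1$. Hence it is a conic bundle over $\bP^1$ with at most $7$ singular fibers.

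In (2) and (3), let $V$ be the anticanonical model of $Y_i$. It is a canonical Fano threefold. The birational map $X_i\dashrightarrow V\subset\bP^h$ is given by a subsystem of $|-mK_{X_i}|$ without fixed components.

In (2), we have $\rho(B_i)=1$, and $B_i$ has Du Val singularities by \cite[Theorem 1.2.7]{MP}. Let $C\subset B_i$ be a general very ample curve, and $S\subset X_i$ its preimage. Then $S\to C$ is a conic bundle with smooth total space and $s\ge \Delta\cdot C$ singular fibers. The divisor $-K_{X_i}|_S$ is nef and big. By adjunction,
$$
0<K_{X_i}^2\cdot S=K_S^2+4C^2=8(1-g(C))-s+4C^2=-4K_{B_i}\cdot C-s.
$$
Thus $-(4K_{B_i}+\Delta)$ is ample, and so is $-K_{B_i}$.

In (3), a general fiber $S$ of $X_i\to\bP^1$ is a del Pezzo surface, and its image in $V$ has degree at most $m^2K_S^2\le 9m^2$. The closure of the image of $X_i$ in $V\times \bP^1$ has the required degree.
\end{proof}

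\section{Fibrations on rational threefolds}
\label{sect:fib}

No group acts in this section. Let $F=k(t)$, and let $\Sigma$ be a Mori model of low degree over $F$. We attach to it:
\begin{itemize}
\item the splitting field $F'/F$ of the Galois module $\Pic(\bar\Sigma)$;
\item the finite set $\Lambda\subset F'\setminus\{0,1\}$ of cross-ratios of ordered quadruples of degenerate fibers. Here we use the given conic bundle if $\Sigma$ is a conic bundle, and all conic bundles on $\bar\Sigma$ if $\Sigma$ has Picard rank $1$.
\end{itemize}
The set $\Lambda$ is stable under $\lambda\mapsto 1-\lambda$. We call a point of $\bP^1_t$ {\em bad} if $F'$ ramifies over it, or if some $\lambda\in\Lambda$ has a zero or a pole over it. Let $Z\subset \bP^1$ be the finite set of bad points.

\begin{lemm}
\label{lemm:invariance}
The set $Z$ depends only on the field extension $F(\Sigma)/F$.
\end{lemm}

\begin{proof}
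We check that links preserve $F'$ and $\Lambda$. The Galois representation $\Pic(\bar\Sigma)\otimes\bQ$ is unchanged in {\bf (a)}, {\bf (b)}, {\bf (c)}, and changes by a trivial summand in {\bf (d)}. So $F'$ is preserved.

The set $\Lambda$ is clearly preserved by {\bf (a)} and {\bf (b)}. In {\bf (c)}, for degrees $1$ and $2$, the Bertini or Geiser involution exchanges the two conic bundles.

Consider a quartic del Pezzo surface
$$
\sum_{j=1}^5 x_j^2=\sum_{j=1}^5\theta_jx_j^2=0
$$
over $\bar F$. Its conic bundles form five pairs of classes with sum $-K$. The $j$-th pair defines a double cover of $\bP^1\times\bP^1$, ramified in the elliptic curve $E_j=\{x_j=0\}$. The degenerate fibers of either member of the pair lie over the branch points of a double cover $E_j\to\bP^1$. Their cross-ratios are therefore the six Legendre invariants of $E_j$, which are also the cross-ratios of the four $\theta_i$ with $i\ne j$. The two conic bundles in {\bf (c)}, for degree $4$, form such a pair, so they give the same $\Lambda$.

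In {\bf (d)}, let $x$ be the blown up point. The new conic bundle is cut out by the hyperplanes tangent at $x$ to the quadrics of the pencil. Its five degenerate fibers correspond to the singular quadrics. So, on both sides, $\Lambda$ is the set of cross-ratios of $\theta_1,\ldots,\theta_5$.
\end{proof}

We write $Z(\cK/F)$ for this set, where $\cK=F(\Sigma)$. Our goal is:

\begin{theo}
\label{thm:bad}
There is a constant $M$ with the following property. If $\cK\simeq k(\bP^3)$, and $F\subset \cK$ is a subfield isomorphic to $k(t)$ such that $\cK/F$ has a Mori model of low degree, then
$$
|Z(\cK/F)|\le M.
$$
\end{theo}

We need one estimate for conic bundles, and one for bounded families.

\begin{lemm}
\label{lemm:adjoint}
Let $\cK$ be the function field of a conic over $L\simeq k(\bP^2)$, and let $F\subset L$ be a pencil with $4\le r=r(F)\le 7$. Put
$$
c=\frac{2}{r},\quad \beta=\frac{|Z(\cK/F)|}{42}-2.
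$$
Let $Y$ be a smooth projective model of $L$ on which $F$ defines a morphism to $\bP^1$, with fiber $f$. Then $K_Y+c\Delta_Y-\beta f$ is pseudo-effective.
\end{lemm}

\begin{proof}
We have $(K_Y+c\Delta_Y)\cdot f=0$. Every reducible fiber contains a $(-1)$-curve $E$ with $(K_Y+c\Delta_Y)\cdot E\le 0$. Indeed, a component of negative degree is a $(-1)$-curve by Lemma~\ref{lemm:CI}, and if there is none, then all components have degree zero. If $\pi:Y\to Y'$ contracts $E$, then
$$
K_Y+c\Delta_Y-\pi^*(K_{Y'}+c\Delta_{Y'})
$$
is effective. So we may assume that $Y\to\bP^1$ is a $\bP^1$-bundle.

Let $\Delta_Y$ consist of a horizontal part $\Delta_h$ and $v$ fibers. The class $\omega=K_Y+2f$ satisfies $\omega^2=0$ and $\omega\cdot f=-2$. Write
$$
\Delta_h\equiv -\tfrac{r}{2}\,\omega+bf.
$$
Then $K_Y+c\Delta_Y\equiv (c(b+v)-2)f$. The ramification divisor of $\Delta_h\to\bP^1$ has degree
$$
(\omega+\Delta_h)\cdot\Delta_h=2(r-1)b.
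$$

Suppose that $\Delta_h$ is \'etale over $t_0$, and that the fiber over $t_0$ is not in $\Delta_Y$. Then all cross-ratios are units over $t_0$. Also, $\Delta_Y$ is smooth near this fiber, so the residue covers are unramified over $t_0$. The field $F'$ is the compositum of the Galois closures of these covers, because $\Pic(\bar\Sigma)\otimes\bQ$ is spanned by $K_\Sigma$ and the components of the degenerate fibers. Hence $t_0$ is not bad. We conclude that
$$
|Z(\cK/F)|\le 2(r-1)b+v\le 2(r-1)(b+v),
$$
so that $c(b+v)\ge |Z(\cK/F)|/42$.
\end{proof}

\begin{lemm}
\label{lemm:family}
Consider the irreducible threefolds in $\bP^h\times\bP^1$ of degree at most $e+27m^2$, whose generic fiber over $\bP^1$ is birational to a Mori model of low degree. The number of their bad points is bounded by a constant $M_0$.
\end{lemm}

\begin{proof}
These threefolds occur as fibers of a family $\mathcal X\subset \bP^h\times\bP^1\times T$, with $T$ of finite type. Call the corresponding points of $T$ {\em relevant}. By Noetherian induction, we may assume that $T$ is irreducible and that the relevant points are dense, and it suffices to treat those in a dense open subset. We may also replace $T$ by a generically finite cover.

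Let $\Omega$ be an algebraic closure of $k(T)$. A dense set of fibers of $\mathcal X\to\bP^1\times T$ consists of rational surfaces. Rationality is constant in smooth projective families of surfaces. Hence the generic fiber of $\mathcal X_\Omega\to\bP^1_\Omega$ is geometrically rational. Choose a Mori model $\Sigma$ of it over $\Omega(t)$. Let $C\to\bP^1_\Omega$ be the Galois cover defined by the splitting field of $\Pic(\bar\Sigma)$.

After a generically finite base change, we can spread out over $T$ the surface $\Sigma$, its Mori structure, its birational map to the generic fiber, the cover $C$, and a basis of $\Pic(\bar\Sigma)$. For general $\tau\in T$, the cover $C_\tau$ is irreducible, with the same Galois group acting in the same way on the Picard group. So $\Sigma_\tau$ is a Mori model for $\mathcal X_\tau$, of the same type and degree as $\Sigma$. As relevant points are dense, the degree is low. For general $\tau$, the cross-ratios of $\Sigma_\tau$ are the specializations of those of $\Sigma$. Their degrees as functions on $C_\tau$, and the number of branch points of $C_\tau$, do not depend on $\tau$.
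\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bad}]
Put $M=\max(M_0,462)$, and assume that there are more than $M$ bad points. Then $\beta>9$, in the notation of Lemma~\ref{lemm:adjoint}. The MMP over $\bP^1_t$ gives a Mori fiber space $X_0/B_0$ with function field $\cK$ and $F\subseteq k(B_0)$. Choose a chain \eqref{eqn:chain}. We show that
$$
F\subseteq k(B_i)\quad\Longrightarrow\quad F\subseteq k(R_i)\subseteq k(B_{i+1}).
$$
This is a contradiction, since $B_l$ is a point.

The implication is clear if $\dim R_i=\dim B_i$, so let $\dim R_i<\dim B_i$. If $B_i$ is a curve, then $k(B_i)=F$, and Lemmas~\ref{lemm:links}(3) and \ref{lemm:family} give at most $M_0$ bad points, contrary to our assumption.

So $B_i$ is a surface. The generic fiber of $B_i\dashrightarrow\bP^1_t$ is dominated by a geometrically rational surface, so that $F$ is a pencil in $L=k(B_i)$. The associated conic bundle is a Mori model of $\cK/F$. It has low degree, i.e., $4\le r(F)\le 7$. We apply Lemma~\ref{lemm:adjoint} on a model $Y$ dominating $B_i$, and note that $c\le 1/2$.

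Suppose that $R_i$ is a point. Push forward to $B_i$ and intersect with the ample Cartier divisor $-K_{B_i}$, which has degree at least $1$ on the image of $f$. By Lemma~\ref{lemm:links}(2),
$$
\beta\le -K_{B_i}\cdot (K_{B_i}+c\Delta)\le (4c-1)K_{B_i}^2\le 9,
$$
which is impossible.

So $R_i$ is a curve. Let $f_1$ be the fiber of $Y\to R_i$. If $k(R_i)\ne F$, then $f\cdot f_1\ge 1$, and Lemma~\ref{lemm:links}(1) gives
$$
\beta\le (K_Y+c\Delta_Y)\cdot f_1\le -2+7c\le 3/2.
$$
Hence $k(R_i)=F$.
\end{proof}

\section{Groups of order prime to $30$}
\label{sect:groups}

In this section and the next, $G$ is a finite group of order prime to $30$. In particular, every action of $G$ on a set with at most $6$ elements is trivial. Actions of $G$ on varieties over a $G$-field are understood to be semilinear.

\begin{lemm}
\label{lemm:projective}
Let $L$ be a diagonal $G$-field.
\begin{enumerate}
\item Every one-dimensional $L$-vector space with a semilinear $G$-action is spanned by a $G$-eigenvector.
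\item If $G$ acts on $\bP^j_L$ with $j\le 2$, then $L(\bP^j)$ is diagonal.
\end{enumerate}
\end{lemm}

\begin{proof}
The group $L^\times/k^\times$ is a permutation $G$-module, with basis the irreducible polynomials in the diagonal coordinates, up to scalars. Hence the map $\mathrm H^1(G,k^\times)\to \mathrm H^1(G,L^\times)$ is surjective. This is (1).

For (2), write $\bP^j_L=\bP(V)$. The obstruction to a semilinear lift of the action to $V$ lies in $\mathrm H^2(G,L^\times)$. It is killed by $j+1$ and by $|G|$, so it vanishes. Let $G_0$ be the kernel of the action on $L$. The degrees of irreducible representations of $G_0$ divide $|G_0|$, so $V$ is a sum of weight spaces $V_\chi$ for $G_0$. There are at most three of them, and thus each is $G$-stable.

By (1), applied to $\det V_\chi$, the character $\chi^{\dim V_\chi}$ extends to $G$. As $\dim V_\chi$ is prime to $|G|$, the character $\chi$ extends to a character $\psi$ of $G$. By Galois descent for $G/G_0$, the space $V_\chi\otimes\psi^{-1}$ has an invariant basis. So $V$, and its dual, have bases of eigenvectors. Ratios of these give diagonal coordinates on $\bP(V)$.
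\end{proof}

\begin{lemm}
\label{lemm:minimal}
Let $F$ be a $G$-field isomorphic to $k$ or $k(t)$, and let $\Sigma$ be a surface over $F$ with a $G$-action.
\begin{enumerate}
\item If $\Sigma\to\bP^1_F$ is a relatively $G$-minimal conic bundle, then $\Sigma$ has Picard rank $2$.
\item If $\Sigma$ is $G$-minimal, then $G$ acts trivially on $\Pic(\Sigma)$, and $\Sigma$ is minimal over $F$.
\end{enumerate}
\end{lemm}

\begin{proof}
Suppose that the fiber over a closed point has two components. The stabilizer of this point has odd order, so it preserves both. The $G$-orbit of one of them can then be contracted. This proves (1).

For (2), it suffices to show that $G$ acts trivially on $\Pic(\Sigma)$, since then every contraction over $F$ is equivariant. By (1) and the equivariant MMP, we may assume that $\Sigma$ is a del Pezzo surface with $\Pic(\Sigma)^G$ of rank $1$. Let $\Gamma\subseteq W$ be the image of the Galois group. Let $\Gamma_G\subseteq W$ be the image of the group of all lifts to $\bar\Sigma$ of elements of $G$. Then $\Gamma_G/\Gamma$ is a quotient of $G$, and has order $1$ or $7$. Put
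$$
P=(K_\Sigma^\perp\otimes\bQ)^\Gamma .
$$

Assume that $P\ne 0$. Then $\Gamma_G/\Gamma$ has order $7$ and $K_\Sigma^2\le 2$. An element $\sigma\in\Gamma_G$ of order $7$ has no invariants in $P$. By Sylow's theorem, $\sigma$ cyclically permutes $E_1,\ldots,E_7$ and fixes the other vectors of some standard basis $H,E_1,E_2,\ldots$ of $\Pic(\bar\Sigma)$. Thus $P$ is the $6$-dimensional span of the $E_i-E_j$, for $i,j\le 7$.

The pointwise stabilizer of $P$ in the Weyl group $W$ is generated by the reflections in the roots orthogonal to $P$. There are no such roots if $K_\Sigma^2=2$. If $K_\Sigma^2=1$, the only ones are
$$
\pm(3H-E_1-\cdots-E_7-2E_8).
$$
The orthogonal complement of $P$ in $K_\Sigma^\perp\otimes\bQ$ has dimension $1$, respectively $2$. In both cases $\Gamma$ fixes a nonzero vector in it, contradicting the definition of $P$. Hence $P=0$, and $\Pic(\Sigma)$ has rank $1$.
\end{proof}

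\begin{coro}
\label{coro:surfaces}
Every rational $G$-field of transcendence degree at most $2$ is diagonal.
\end{coro}

\begin{proof}
By Lemma~\ref{lemm:minimal}, a $G$-minimal model is a point, $\bP^1$, $\bP^2$, or a Hirzebruch surface with an invariant ruling. Apply Lemma~\ref{lemm:projective}(2), twice in the last case.
\end{proof}

\begin{lemm}
\label{lemm:torus}
If $G\subset\Cr_3$ normalizes a nontrivial algebraic torus $T\subset \Cr_3$, then $\cK=k(\bP^3)$ is diagonal.
\end{lemm}

\begin{proof}
The torus has dimension at most $3$, and finite subgroups of $\GL_3(\bZ)$ have order dividing $48$. So $G$ centralizes $T$. The field $L=\cK^T$ is rational, and is diagonal by Corollary~\ref{coro:surfaces}. For each character of $T$, the corresponding eigenspace in $\cK$ is a $G$-stable line over $L$. By Lemma~\ref{lemm:projective}(1), it contains a $G$-eigenvector. The eigenvectors attached to a basis of the character lattice are algebraically independent generators of $\cK$ over $L$.
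\end{proof}

\section{Linearization}
\label{sect:lin}

In this section, we prove Theorem~\ref{thm:main}. Let $G$ act faithfully on $\cK=k(\bP^3)$, and let $X\to B$ be a $G$-Mori fiber space with function field $\cK$. We argue according to the dimension of $B$.

By a {\em $G$-fibration of degree $\delta$} we mean a $G$-stable subfield $F\subset\cK$, isomorphic to $k(t)$, together with a surface $\Sigma$ over $F$ such that $F(\Sigma)=\cK$, the group $G$ acts regularly on $\Sigma$, and $K_\Sigma^2=\delta$.

\subsection{When $B$ is a point}

\begin{lemm}
\label{lemm:fano}
There is a constant $N_0$ such that $\cK$ is diagonal whenever $B$ is a point and $|G|>N_0$.
\end{lemm}

\begin{proof}
The group $G$ acts faithfully on $U=\mathrm H^0(X,-mK_X)$, and $X$ has degree at most $e$ in $\bP(U^\vee)$, where $\dim U\le h+1$. By Jordan's theorem, $G$ has a normal abelian subgroup $A$ of bounded index. Let $T_A\subset\GL(U)$ be the torus acting by scalars on each weight space of $A$. Let $D\subseteq T_A$ be the stabilizer of $X$. Then $A\subseteq D$, and $G$ normalizes $D$.

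Choose a basis of $A$-eigenvectors. Then $D$ is the subgroup of $T_A$ on which all monomials of the Chow form of $X$ have the same weight. The degree of this form is bounded, so $D$ belongs to a finite list of subgroups of the diagonal torus. In particular, its number of components is bounded. If $|G|$ is large, the identity component of $D$ therefore acts nontrivially on $X$, and Lemma~\ref{lemm:torus} applies.
\end{proof}

\subsection{When $B$ is a surface}
We begin with two remarks on a conic over a $G$-field $L\simeq k(\bP^2)$, with function field $\cK$ and class $\alpha$.
\begin{itemize}
\item If $\alpha\ne 0$, then $G$ acts faithfully on $L$. Indeed, a nontrivial $L$-automorphism of the conic of odd order has two geometric fixed points. Their tangent eigenvalues are distinct roots of unity, so both points are $L$-rational.
\item A $G$-stable pencil $F\subset L$ gives a $G$-fibration of degree $8-r(F)$. To see this, run the equivariant MMP over $\bP^1_F$ and apply Lemma~\ref{lemm:minimal}(1).
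\end{itemize}

\begin{lemm}
\label{lemm:conic}
If $B$ is a surface and $|G|>121$, then $\cK$ is diagonal, or has a $G$-fibration of degree at least $1$.
\end{lemm}

\begin{proof}
The field $L=k(B)$ is diagonal by Corollary~\ref{coro:surfaces}. If $\alpha=0$, then $\cK$ is diagonal by Lemma~\ref{lemm:projective}(2). So assume that $\alpha\ne 0$. It suffices to find a $G$-stable pencil with $r\le 7$.

Forgetting the action, run the MMP over $B$ to get a Mori fiber space $X_0/B_0$ with $k(B_0)=L$. Choose a chain \eqref{eqn:chain}, and let $i$ be the first index with $k(R_i)\ne L$. Then $k(B_i)=L$. Let $Y$ be a smooth projective model of $L$ dominating $B_i$, such that $G$ acts regularly on $Y$ and $\Delta_Y$ has simple normal crossings. By Lemma~\ref{lemm:links}(1) and (2), the divisor
$$
K_Y+\tfrac14\Delta_Y
$$
is not pseudo-effective.

Run the $G$-equivariant MMP for the klt pair $(Y,\frac14\Delta_Y)$. By Lemma~\ref{lemm:CI}, each of its steps is $K$-negative. Hence the surfaces stay smooth, and we end with one of the following:
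\begin{itemize}
\item a $G$-conic bundle whose fiber $f$ satisfies $(K+\frac14\Delta)\cdot f<0$;
\item a del Pezzo surface of invariant Picard rank $1$, with $-(K+\frac14\Delta)$ ample.
\end{itemize}
The first case gives the required pencil.

In the second case, the surface is $\bP^2$, by Lemma~\ref{lemm:minimal}, and $\deg\Delta\le 11$. By the proof of Lemma~\ref{lemm:projective}, we may assume that $G$ lies in the diagonal torus $\bG_m^2$. The equation of $\Delta$ is semi-invariant. So the ratios of its monomials lie in the lattice of characters of $\bG_m^2$ that are trivial on $G$, which has index $|G|$. The determinant of any two such ratios is at most $11^2<|G|$ in absolute value, and hence vanishes. Thus $\Delta$ is invariant under a one-dimensional subtorus. The orbits of this subtorus define a $G$-stable pencil. The generic orbit is disjoint from $\Delta$, so $r\le 2$.
\end{proof}

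\subsection{When $B$ is a curve}
In this case the generic fiber of $X\to B$ gives a $G$-fibration of degree at least $1$. We treat all such $G$-fibrations, including those of Lemma~\ref{lemm:conic}. Contractions increase the degree, so we may assume that $\Sigma$ is $G$-minimal. By Lemma~\ref{lemm:minimal}, it is then minimal over $F$.

Write $F=k(t)$, with $t$ an eigenvector, and let $G_0$ be the kernel of the action on $F$. Then $G_0\subseteq\Aut_F(\Sigma)$.

\begin{lemm}
\label{lemm:high}
If $\cK$ has a $G$-fibration of degree at least $5$, then it is diagonal.
\end{lemm}

\begin{proof}
If $G_0=1$, then $\Sigma$ descends to a surface of degree at least $5$ over $F^G\simeq k(t)$, which is rational. So $\cK=k(t,x,y)$, with $x,y$ invariant.

Assume that $G_0\ne 1$. If $\Sigma$ is $\bP^2_F$ or a $\bP^1$-bundle over $\bP^1_F$, we apply Lemma~\ref{lemm:projective}(2). Otherwise, $\Sigma$ has Picard rank $1$ and degree $5$, $6$, or $8$, and $G_0$ acts trivially on $\Pic(\bar\Sigma)$.
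\begin{itemize}
\item Degree $5$ is impossible, since $\Aut(\bar\Sigma)\simeq\fS_5$.

\item In degree $6$, the group $G_0$ consists of $F$-points of the torus $\Aut^\circ(\Sigma)$. The Galois group acts on its lattice through a group $\Gamma$ of order dividing $12$, which is transitive on the six lines and so has no invariants. Since $F$ contains all roots of unity, the torsion $F$-points of this torus are killed by $|\Gamma|$. So this case is impossible too.

\item In degree $8$, the Galois group exchanges the factors of $\bar\Sigma=\bP^1\times\bP^1$ and commutes with $G_0$. Hence $G_0$ acts faithfully on both factors. It is cyclic, and has four fixed points, with tangent characters $(\chi^{\pm1},\chi^{\pm1})$. The point with characters $(\chi,\chi)$ is unique, so it is $F$-rational. The group $G$ permutes the at most four $F$-rational fixed points of $G_0$, so it fixes each of them. Projection from such a point is a $G$-equivariant birational map to $\bP^2_F$, and Lemma~\ref{lemm:projective}(2) applies. \qedhere
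\end{itemize}
\end{proof}

\begin{lemm}
\label{lemm:low}
If $\Sigma$ has low degree and $|G|>7M$, then $\cK$ is diagonal.
\end{lemm}

\begin{proof}
If $\Sigma$ has Picard rank $1$, then $G_0$ embeds into $W$. If $\Sigma$ is a conic bundle, then $G_0$ acts faithfully on its base, by the remarks before Lemma~\ref{lemm:conic}. It then acts faithfully on the set of degenerate fibers, whose number is between $4$ and $7$. In both cases $|G_0|\le 7$.

Thus all $G$-orbits in $\bP^1_t\setminus\{0,\infty\}$ have more than $M$ points. The set $Z(\cK/F)$ is $G$-stable, by Lemma~\ref{lemm:invariance}. Theorem~\ref{thm:bad} now gives
$$
Z(\cK/F)\subseteq\{0,\infty\}.
$$
It follows that $F'=k(s)$, with $s^n=t$ for some $n$. For $\lambda\in\Lambda$, both $\lambda$ and $1-\lambda$ are monomials in $s$. Hence
$$
\Lambda\subset k.
$$
Let $\tilde G$ be the group of automorphisms of $\cK\otimes_FF'$ extending elements of $G$. It is an extension of $G$ by $\Gal(F'/F)=\mu_n$, and $s$ is an eigenvector for it.

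Suppose that $\Sigma$ has Picard rank $1$. Then $\Sigma_{F'}$ is the blowup of $\bP^2_{F'}$ in rational points $p_1,p_2,\ldots$ in general position. Take $p_1,\ldots,p_4$ as the standard frame. The affine coordinates of the other points are cross-ratios of degenerate fibers in the pencils of lines through $p_1$ and through $p_2$. So they are constant, and $\Sigma_{F'}=S\times_k F'$, for a del Pezzo surface $S$ over $k$. The group $\Aut(S)$ is finite, so it equals $\Aut(S_{F'})$. Therefore, $\tilde G$ acts on $S\times\bG_m$ by maps
$$
(p,s)\mapsto (a(p),\zeta s),\quad a\in\Aut(S),\quad \zeta\in k^\times.
$$
Scaling $s$ commutes with these maps. It induces a nontrivial $\bG_m$-action on $\cK=k(S\times \bG_m)^{\mu_n}$ commuting with $G$, and Lemma~\ref{lemm:torus} applies.

Suppose that $\Sigma$ is a conic bundle. Let $L$ be the function field of its base, and $\alpha\in \Br(L)$ the class of its generic fiber. Over $F'$, the base has a coordinate $x$ in which the degenerate fibers lie over constants $x_1,\ldots,x_r\in\bP^1(k)$. Since $r\ge 4$ and $\tilde G$ permutes these points, it acts on $x$ by M\"obius transformations with constant coefficients. So scaling $s$ defines a $\bG_m$-action, commuting with $G$, on the model
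$$
B^\circ=(\bP^1_x\times\bG_m)/\mu_n
$$
of $L$.

The class $\alpha$ is unramified on $\bP^1_{F'}$, and hence vanishes in $\Br(F'(x))$. The quotient map to $B^\circ$ is \'etale, and sends each curve $\bP^1_x\times\{s\}$ isomorphically onto a fiber of $B^\circ\to\bG_m/\mu_n$. So $\alpha$ is unramified along these fibers. Its ramification curve on $B^\circ$ is thus the image of the curves $\{x_j\}\times\bG_m$, which is $\bG_m$-invariant. Consequently, $L^{\bG_m}$ is a $G$-stable pencil with at most $2$ ramification points. It gives a $G$-fibration of degree at least $6$, and Lemma~\ref{lemm:high} applies.
\end{proof}

Lemmas~\ref{lemm:fano}--\ref{lemm:low} prove Theorem~\ref{thm:main}, with $N=\max(N_0,7M)$.

\section{Conjugacy classes and torsion primes}
\label{sect:conj}

\begin{proof}[Proof of Corollary~\ref{coro:class}]
By Theorem~\ref{thm:main}, every action is given by three characters $\chi_1,\chi_2,\chi_3$ generating $G^\vee$. By \cite[Theorem 7.1]{RY}, two such actions are conjugate if and only if the elements
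$$
\chi_1\wedge\chi_2\wedge\chi_3\in\wedge^3G^\vee\simeq\bZ/a
$$
agree up to sign. These elements range over all generators of $\bZ/a$, and $\Aut(G)$ permutes the generators transitively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elements}]
If $\gcd(n,30)=1$, apply Corollary~\ref{coro:class} to $C_n$. Otherwise, let $q\in\{2,3,5\}$ divide $n$, and note that $n>q$. For an elliptic curve $E$ given by $y^2=x^3+\lambda x+\mu$, consider the rational elliptic surface
$$
S_E:\quad y^2=x^3+\lambda x+\mu+u^q,
$$
with the automorphism $\sigma: u\mapsto\zeta_qu$. The fiber over $u=\infty$ is singular. So $E$ is the only curve of positive genus fixed pointwise by $\sigma$. Let
$$
g_E=(\sigma,\zeta_n)\in\Aut(S_E\times\bP^1).
$$
This is an element of order $n$, and the fixed locus of $g_E^q$ is $S_E\times\{0,\infty\}$. We show that its conjugacy class determines $E$. The argument is an instance of the incompressibility of Burnside symbols \cite{KT}.

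Suppose that a birational map conjugates $g_E$ to $g_{E'}$. Let $v$ be the valuation along $S_E\times\{0\}$. Its center on $S_{E'}\times\bP^1$ is invariant under $g_{E'}$ and is fixed pointwise by $g_{E'}^q$. If the center is a divisor, then $S_E$ and $S_{E'}$ are equivariantly birational, and $E\simeq E'$.

Otherwise, $v$ is extracted by successively blowing up its centers, generically \cite[Lemma 2.45]{KM}. These blowups are equivariant. So $S_E$ is equivariantly birational to the projectivization of a linearized vector bundle over a point or over a curve, and this curve is rational. On such a surface, the curves fixed pointwise are lines, fibers, or sections. None of them has positive genus, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
By Theorem~\ref{thm:main}, no prime $p>N$ is a torsion prime of $\Cr_3$.

Let $d\ge 5$, let $p$ be any prime, and let $n>M$ be a multiple of $p$. Let $Y$ be a smooth projective model of the threefold
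$$
y^2-(1-t^{2n})z^2=x^3-3x+2t^n,
$$
on which the action of $\mu_p$ by scaling $t$ is regular. Over $F=k(t)$, the cubic on the right is irreducible, and its discriminant is $108(1-t^{2n})$, which is not a square. For a surface $y^2-az^2=P(x)$, with $P$ an irreducible cubic of discriminant $a$, the product with $\bP^3$ is rational over $F$ by \cite{BCTSS}, and so is the product with $\bP^2$, by \cite{SB}. Hence $Y\times\bP^{d-3}$ is rational.

The generic fiber of $Y\dashrightarrow\bP^1_t$ is birational to a conic bundle over $\bP^1_x$ with four ramification points, namely, the roots of the cubic and $\infty$. Its splitting field contains $\sqrt{1-t^{2n}}$, so it has at least $2n$ bad points. By Theorem~\ref{thm:bad}, $Y$ is not rational. Being a unirational threefold, it is then not ruled.

Let $A_0=\mu_p^{d-3}$ act diagonally on $\bP^{d-3}$, and let $A=\mu_p\times A_0$ act on $Y\times\bP^{d-3}$. Suppose that $A$ lies in a torus $T\subset\Cr_d$. Then $\dim T\ge d-2$, so the field of $T$-invariants is rational, and $T$ is conjugate to a group of diagonal matrices. In particular, $A_0$ is linearizable. We show that this is impossible.

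Let $X$ be a smooth projective $d$-fold with a faithful $A_0$-action. Components of $X^{A_0}$ have dimension at most $3$. Along a three-dimensional one, the normal characters form a basis of $A_0^\vee$, and so are distinct. We claim that the existence of a {\em non-ruled} three-dimensional component is unaffected by the blowup of a smooth invariant center $C$.
\begin{itemize}
\item The components not contained in $C$ correspond birationally to those not contained in the exceptional divisor.
\item If a three-dimensional component is contained in $C$, then the normal bundle of $C$ restricts on it to a sum of line bundles with distinct characters. Each of them gives an isomorphic component on the blowup.
\item A component contained in the exceptional divisor is a projective bundle over a component of $C^{A_0}$. If it is three-dimensional and not ruled, it maps isomorphically onto a component of $X^{A_0}$.
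\end{itemize}
By equivariant weak factorization \cite{AKMW}, this property is an equivariant birational invariant. It holds for $Y\times\bP^{d-3}$, and fails for linear actions on $\bP^d$.
\end{proof}

\end{document}
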